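\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rb}{\overline{\rho}}

\begin{document}

\title[Consecutive powers and Abel's conjecture]{Sums of two consecutive powers, and Abel's conjecture for signature $(n,n,m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

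\begin{abstract}
We prove that, for every $m\geq 2$ and all sufficiently large $n$, neither the sum nor the difference of two consecutive positive $n$-th powers is an $m$-th power. More generally, in a coprime solution of $a^n\pm b^n=z^m$ with $z$ odd and $n$ large, each of $a$, $b$, $z$ has many prime factors, and $a$, $b$, $a-b$ have nearly the same logarithmic size. No hypothesis on class numbers or on images of Galois representations is needed. The proof combines Darmon's Frey Jacobians, a cyclotomic descent, and an inequality of Runge type.
\end{abstract}

\maketitle

\section{Introduction}

Let $n,m\geq 2$ be integers. This paper concerns the generalized Fermat equation of signature $(n,n,m)$, which we write as
\begin{equation}\label{eqn:nnm}
a^n\pm b^n=z^m, \qquad a>b\geq 1, \quad z\geq 1,\quad \gcd(a,b)=1.
\end{equation}
For each pair of exponents with $2/n+1/m<1$ there are finitely many solutions \cite{DG}, and the Fermat--Catalan conjecture predicts that there are none once $n$ is large. Darmon and Merel \cite{DM} proved this when $m$ is divisible by $2$ or $3$. It is open for every other $m$; see \cite{BMS} for a survey.

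Two approaches have been developed for prime exponents $n=p$ and $m=r$. The first factors the left-hand side over the $p$-th cyclotomic field, and leads to results under assumptions on class numbers \cite{MiFC}. The second is Darmon's program \cite{Darmon}, which attaches to a solution a hyperelliptic Jacobian with real multiplication. These Jacobians are now known to be modular, by work of Mocanu, Pacetti and Villagra Torcomian \cite{MPV}. Two obstructions remain. The mod $p$ representation could have dihedral image, as it does for the trivial solution $z=0$. It could also be reducible, as it is for the trivial solution $b=0$. For elliptic curves the latter possibility is removed by Mazur's theorem, of which no analogue is known in higher dimension. For $r=5$, Chen and Koutsianas \cite{CK} solve the equation under $2$-adic and $5$-adic conditions that avoid both obstructions.

For Fermat's equation there is a classical intermediate problem. Abel asserted in 1823 that none of the three unknowns can be a prime power. The case that resisted all attempts before Wiles is the one in which two of the unknowns are consecutive \cite[Lecture IV]{Ribenboim}. The same question for \eqref{eqn:nnm} leads to the equations
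\begin{equation}\label{eqn:consec}
(x+1)^n\pm x^n=z^m .
\end{equation}
For small $n$ they have some well-known solutions, such as
\[
2^3+1^3=3^2,\qquad 8^3-7^3=13^2,\qquad 120^2+119^2=13^4 .
\]
When $n$ is fixed, \eqref{eqn:consec} is a superelliptic equation, and linear forms in logarithms bound $m$. Recent results on the sum in this direction are due to Koutsianas and Tzanakis \cite{KT} and to Pint\'er \cite{Pinter}, and a class number criterion for prime exponents is given in \cite{Crit}. We fix $m$ instead, and allow both $x$ and $n$ to vary.

\begin{thm}\label{thm:consec}
Let $m\geq 2$. If $n$ is sufficiently large in terms of $m$, then neither of the equations \eqref{eqn:consec} has a solution in positive integers $x$, $z$. Consequently they have only finitely many solutions in positive integers $x$, $z$, $n$ with $n\geq 4$.
\end{thm}

This is a special case of the next result. We write $\omega(w)$ for the number of distinct primes dividing $w$.

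\begin{thm}\label{thm:abel}
Let $m\geq 2$ and $C\geq 1$ be integers, with $C=1$ if $m$ is a power of $2$, and let $\eps>0$. Let $n$ be sufficiently large in terms of $m$, $C$, $\eps$, and suppose that
\[
a^n\pm b^n=Cz^m, \qquad a>b\geq 1,\quad z\geq 1,\quad \gcd(a,b)=1.
\]
Then $z$ is not a prime power. If $ab$ is even, then moreover
\[
\min\{\omega(a),\omega(b),\omega(z)\}>1/\eps \qquad\text{and}\qquad \min\{b,\,a-b\}>a^{1-\eps}.
\]
In the first assertion we assume that $C$ is odd.
\end{thm}

Thus Abel's assertion holds for the solutions of \eqref{eqn:nnm} with $z$ odd and $n$ large. For prime exponents we obtain quantitative bounds.

\begin{thm}\label{thm:prime}
Let $r$ be an odd prime, $C\geq 1$ an integer and $0<\eps<1/2$. There is an effectively computable $p_0=p_0(r,C,\eps)$ with the following property. Let $p>p_0$ be prime and let
\begin{equation}\label{eqn:ppr}
x^p+y^p=Cz^r,\qquad x,y,z\in\Z,\quad \gcd(x,y)=1,\quad xy\neq 0,\quad 2\mid xy .
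\end{equation}
Put $H=\max\{|x|,|y|\}$. Then for every $w\in\{x,\,y,\,x+y,\,x-y\}$ we have
\begin{equation}\label{eqn:concl}
\log H>p^{3-\eps},\qquad \omega(w)>p^{3/2-\eps},\qquad \frac{\log|w|}{\log H}>1-p^{-3/4+\eps}.
\end{equation}
\end{thm}

As far as we know, Theorems~\ref{thm:consec} and~\ref{thm:abel} are new for every $m$ coprime to $6$. The preprint \cite{BM} announces, for a separate paper, a cyclotomic treatment of $(x^p+y^p)/(x+y)=p^ez^r$, which would give stronger conclusions. We know of no established proof of that statement and make no use of it.

The solutions of \eqref{eqn:ppr} turn out to lie in the reducible case of Darmon's program, and we use this as a source of information. Reducibility forces a positive proportion of the primes below $p^{2-\eps}$ to divide $xy$. Independently, Stickelberger's theorem shows that $x/y$ lifts to about $r^{\sqrt p}$ cyclic covers of the line over $\Q(\zeta_p)$, whatever the class group may be. An inequality of Runge type on these covers limits how much of the height of a solution can be concentrated at a few places. When $x+y=\pm 1$ or $x-y=\pm1$, for example, it gives $\log H\ll p^{3/2}(\log p)^2$, and then $xy$ is too small to be divisible by all those primes. The use of Stickelberger's theorem together with binomial series comes from work on Catalan's equation by Bugeaud and Hanrot \cite{BH} and Mih\u{a}ilescu \cite{MiCat}. Runge's method was applied to the Nagell--Ljunggren equation by Bennett and Levin \cite{BL}.

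\section{Preliminaries}

Throughout, $r$ is an odd prime.

\subsection{An inequality of Runge type}\label{sec:runge}

Let $M$ be a number field containing the group $\mu_r$ of $r$-th roots of unity. For a place $v$ of $M$, let $|\cdot|_v$ extend the usual real or $q$-adic absolute value of $\Q$, and put $d_v=[M_v:\Q_v]/[M:\Q]$. The height of $s\in M^*$ is
\[
h(s)=\sum_v d_v\log^+|s|_v=\sum_v d_v\log^+|1/s|_v .
\]
Fix distinct $c_1,\dots,c_D\in M^*$. Let $\kappa_v=2$ if $v$ is archimedean and $\kappa_v=|r|_v^{-2}$ otherwise, and define
\[
R_v=\kappa_v\max\{1,|c_1|_v,\dots,|c_D|_v\},\qquad \Lambda=\sum_v d_v\log R_v .
\]
Note that $\Lambda>1$. For $s\in M^*$ put
\[
\lambda_v=d_v\log^+\frac{1}{R_v|s|_v}.
\]
For any set $V$ of places we have
\begin{equation}\label{eqn:mass}
\sum_{v\in V}d_v\log^+|1/s|_v-\Lambda\;\leq\;\sum_{v\in V}\lambda_v\;\leq\; h(s).
\end{equation}
Given integers $e_1,\dots,e_D$, consider the binomial series
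\[
F(T)=\prod_{i=1}^D(1-c_iT)^{e_i/r}\in 1+TM[[T]].
\]
At a finite place $\bigl|\binom{e/r}{k}\bigr|_v\leq\kappa_v^k$ for all $e\in\Z$. So if $\lambda_v>0$, the series converges at $s$ in $M_v$, and we denote its sum by $F_v(s)$.

The next proposition is a version for cyclic covers of theorems of Sprind\v{z}uk, Bombieri \cite{Bombieri} and D\`ebes \cite{Debes}, and the proof follows their auxiliary function method. We give it in full because the dependence on $D$ is essential for us.

\begin{prop}\label{prop:runge}
Suppose that not all $e_i$ are divisible by $r$. Let $s,\alpha\in M^*$ satisfy $c_is\neq1$ for all $i$ and $\alpha^r=\prod_i(1-c_is)^{e_i}$. For $v$ with $\lambda_v>0$ put $\xi_v=\alpha/F_v(s)\in\mu_r$. Then for every $\xi\in\mu_r$,
\[
\sum_{v\,:\,\xi_v=\xi}\lambda_v=\frac{h(s)}{r}+O\Bigl(\sqrt{D\Lambda\,(h(s)+\Lambda)}\Bigr),
\]
where the implied constant depends only on $r$.
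\end{prop}

\begin{proof}
Write $h=h(s)$. By \eqref{eqn:mass} the $r$ sums add up to at least $h-\Lambda$, so it is enough to prove the upper bound for each of them. Replacing $\alpha$ by $\alpha/\xi$, we may take $\xi=1$. Let $S$ be the set of places with $\lambda_v>0$ and $\xi_v=1$, and let $\lambda=\sum_{v\in S}\lambda_v$.

The curve $W^r=\prod_i(1-c_iT)^{e_i}$ is geometrically irreducible. It contains the points $P_0=(0,1)$ and $P=(s,\alpha)$, at which $T$ is unramified, and the expansion of $W$ at $P_0$ is $F$. The functions
\[
G_j=W^j\prod_i(1-c_iT)^{-\lfloor je_i/r\rfloor},\qquad 0\leq j<r,
\]
are linearly independent over $M(T)$. Each $G_j^r$ is a product of the $1-c_iT$ with exponents between $0$ and $r-1$. Hence $G_j$ is integral over $M[T]$, and on every branch
\begin{equation}\label{eqn:Gbound}
|G_j|_v\leq\prod_i\max\{1,|1-c_iT|_v\}.
\end{equation}
In the expansion of $G_j$ at $P_0$, the coefficient of $T^k$ has absolute value at most $R_v^k$ if $v$ is finite. If $v$ is archimedean, Cauchy's inequality on $|T|_v<2/R_v$ gives the bound $2^D(R_v/2)^k$.

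Fix $\eta\in(0,1]$. Let $N$ be a large integer, $U=\lceil\eta N\rceil$ and $Z=rN-U$. We look for polynomials $A_j\in M[T]$ of degree less than $N$, not all zero, such that
\[
\Psi=A_0G_0+\dots+A_{r-1}G_{r-1}
\]
vanishes to order at least $Z$ at $P_0$. This is a system of $Z$ linear equations in $rN$ unknowns, whose matrix has height at most $Z\Lambda+D\log 2$. By Siegel's lemma \cite[Section 2.9]{BG} there is a solution whose coefficient vector $A$ satisfies
\[
h(A):=\sum_vd_v\log|A|_v\leq r^2N\Lambda/\eta+o(N).
\]
Here $|A|_v$ is the maximum norm, and $o(N)$ refers to $N\to\infty$ with all other data fixed.

Let $\nu$ be the order of $\Psi$ at $P$. The norm of $\Psi$ to $M(T)$ is a nonzero polynomial of degree at most $r(N+D)$, and is divisible by $T^Z(T-s)^\nu$. Thus $\nu\leq U+rD$, and in particular $\nu<Z$ for large $N$. Let $\beta\in M^*$ be the coefficient of $(T-s)^\nu$ in the expansion of $\Psi$ at $P$. We estimate $\beta$ at every place. Put $\delta_v=2^{N+D}rN$ if $v$ is archimedean and $\delta_v=1$ otherwise.

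Suppose that $v\in S$. Then $P$ lies on the branch given by the expansion $\sum_{k\geq Z}\psi_kT^k$ of $\Psi$ at $P_0$, so that $\beta=\sum_{k\geq Z}\binom{k}{\nu}\psi_ks^{k-\nu}$. The coefficient bounds above, together with $\sum_k\binom{k}{\nu}2^{-k}=2$ in the archimedean case, give
\begin{equation}\label{eqn:inS}
|\beta|_v\leq\delta_v|A|_v\,R_v^{\nu}\,(R_v|s|_v)^{Z-\nu}.
\end{equation}

Suppose that $v\notin S$. The expansion of $\Psi$ at $P$ converges on the disc $|T-s|_v<\varrho_v$, where
\[
\varrho_v=\kappa_v^{-1}\min\{1,|s-1/c_1|_v,\dots,|s-1/c_D|_v\}.
\]
By \eqref{eqn:Gbound} and Cauchy's inequality on this disc,
\begin{equation}\label{eqn:notinS}
|\beta|_v\leq\delta_v|A|_v\,R_v^{D}\max\{1,|s|_v\}^{N+D}\varrho_v^{-\nu}.
\end{equation}
Since $h(s-1/c_i)\leq h+h(c_i)+\log2\leq h+\Lambda$, we have
\[
\sum_vd_v\log(1/\varrho_v)\leq 2D(h+\Lambda).
\]

Inserting \eqref{eqn:inS} and \eqref{eqn:notinS} in the product formula, we obtain
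\[
(Z-\nu)\lambda\leq h(A)+(N+D)h+(D+\nu)\Lambda+2\nu D(h+\Lambda)+\log(2^{N+D}rN).
\]
Divide by $N$ and let $N\to\infty$. As $\lambda\leq h$, the result is
\[
r\lambda\leq h+O\bigl(\Lambda/\eta+\eta D(h+\Lambda)\bigr).
\]
The proposition follows on taking $\eta^2=\Lambda/(D(h+\Lambda))$.
\end{proof}

\subsection{Frey Jacobians and level lowering}\label{sec:frey}

Let $K$ be the maximal real subfield of $\Q(\mu_r)$, of degree $g=(r-1)/2$. A \emph{newform} will be a cuspidal Hilbert newform over $K$ of parallel weight $2$ and trivial character. Let $P_r\in\Z[X]$ be defined by $P_r(u+u^{-1})=u^r+u^{-r}$. For $t\in\Q\setminus\{0,1\}$ let $J_t$ be the Jacobian of the genus $g$ curve
\[
\mathcal{C}_t:\quad Y^2=(X+2)\bigl(P_r(X)+2-4t\bigr).
\]
This is the curve $C_r^+(t)$ of \cite[Section 1.3]{Darmon}, where it is shown that $\OO_K$ acts on $J_t$ by endomorphisms defined over $K$. For each prime $\fp$ of $K$ we thus have a representation
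\[
\rho_\fp:\Gal(\overline{\Q}/K)\to\GL_2(K_\fp).
\]
We use the following standard facts \cite{Ribet}. The determinant of $\rho_\fp$ is the cyclotomic character. At a prime $\fq$ of good reduction, the trace of Frobenius is an element $a_\fq\in\OO_K$, the same for all $\fp$ of residue characteristic different from that of $\fq$, and its conjugates have absolute value at most $2\sqrt{\Norm\fq}$. At a prime of purely toric reduction, $\rho_\fp$ is an extension of the trivial character by the cyclotomic character, twisted by an unramified character of order at most $2$.

\begin{prop}[Mocanu, Pacetti and Villagra Torcomian]\label{prop:modular}
If $t\in\Q$ does not belong to $\{0,1,2,\frac12,4,\frac14,\frac43,\frac34\}$, then the representations $\rho_\fp$ are those attached to a newform.
\end{prop}

This is \cite[Theorem A(1)]{MPV} for the hypergeometric parameters $(1/r,-1/r)$, $(0,0)$, which correspond to $\mathcal{C}_t$ by \cite[Appendix A]{GP}.

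We also need level lowering, which is due to Fujiwara, Jarvis and Rajaei. The form below follows from \cite[Th\'eor\`eme 3.2.2]{BD}. A mod $p$ representation is \emph{finite} at a prime if it comes from a finite flat group scheme there; away from $p$ this means that it is unramified.

\begin{prop}\label{prop:lower}
Let $p\geq 7$ be unramified in $K$, and let $\rb$ be a representation over $\overline{\F}_p$ arising from a newform of level $\mathfrak{a}\mathfrak{b}$. Assume that $\mathfrak{b}$ is squarefree and that $\mathfrak{a}$ is coprime to $p\mathfrak{b}$. If $\rb$ is finite at every prime dividing $\mathfrak{b}$, and irreducible on $\Gal(\overline{\Q}/K(\mu_p))$, then $\rb$ arises from a newform of level dividing $\mathfrak{a}$.
\end{prop}

\subsection{A factorization lemma}

Let $p\neq r$ be an odd prime and $\zeta$ a primitive $p$-th root of unity. For coprime integers $x$, $y$ with $xy(x^2-y^2)\neq0$ put
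\[
\gamma=\zeta x+\zeta^{-1}y,\qquad \Phi=\Norm_{\Q(\zeta)/\Q}(\gamma)=\frac{x^p+y^p}{x+y}.
\]

\begin{lem}\label{lem:factor}
Let $q\neq p$ be a prime dividing $\Phi$. Then $q\equiv1\pmod p$. Exactly one prime of $\Z[\zeta]$ above $q$ divides $\gamma$, and it does so with multiplicity $\ord_q(\Phi)$. If $k$ is an odd multiple of $p$ and $q\nmid k$, then $\ord_q(x^k+y^k)=\ord_q(\Phi)$.
\end{lem}

\begin{proof}
Clearly $q\nmid xy$, and $q\nmid x+y$ because $\Phi\equiv px^{p-1}\pmod{x+y}$. So $-x/y$ has order $p$ modulo $q$, and $q$ splits completely in $\Q(\zeta)$. The congruence $\zeta^{-2}\equiv-x/y$ singles out one prime above $q$, and the multiplicity is found by taking norms. Finally, $(x^k+y^k)/(x^p+y^p)\equiv(k/p)x^{k-p}\pmod q$.
\end{proof}

We call the pair $(x,y)$ \emph{admissible} if $r\mid\ord_q(\Phi)$ for all primes $q\neq p$. In that case
\begin{equation}\label{eqn:ideal}
(\gamma)=(1-\zeta)^e\,\mathfrak{c}^r
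\end{equation}
for some $e\geq0$ and some ideal $\mathfrak{c}$ of $\Z[\zeta]$.

\section{Proof of Theorem~\ref{thm:prime}}

Fix $0<\eps<1/2$ and put $Q=p^{2-\eps/4}$. The proof has a modular half and a cyclotomic half. We state them separately, because in Section~\ref{sec:general} they will be applied to different pairs $(x,y)$.

\begin{prop}\label{prop:small}
There is a constant $c_0=c_0(r,C)>0$ such that, if $p$ is large in terms of $r$, $C$, $\eps$, then every solution of \eqref{eqn:ppr} satisfies
\begin{equation}\label{eqn:small}
\sum_{\substack{q\leq Q,\ q\mid xy\\ q\equiv1\ (\mathrm{mod}\ r)}}\log q\geq c_0Q,
\end{equation}
the sum being over primes.
\end{prop}

\begin{prop}\label{prop:cyclo}
Let $c_0>0$, and let $p$ be large in terms of $r$, $c_0$, $\eps$. If $(x,y)$ is admissible, $xy$ is even and \eqref{eqn:small} holds, then \eqref{eqn:concl} holds.
\end{prop}

If $p>C$, then Lemma~\ref{lem:factor} shows that every solution of \eqref{eqn:ppr} is admissible. All constants in the two proofs are effective, so the propositions imply Theorem~\ref{thm:prime}.

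\subsection{Small primes divide $xy$}

We begin with the reduction of $J_t$. The following lemma is essentially contained in \cite[Section 1]{Darmon}. We include a proof, since it matters that the prime $2$ is not an exception.

\begin{lem}\label{lem:reduction}
Let $q\neq r$ be a prime.
\begin{enumerate}
\item[(a)] If $\ord_q(t)=\ord_q(1-t)=0$, or if $\ord_q(t)$ is a negative multiple of $r$, then $J_t$ has good reduction at $q$.
\item[(b)] If $e=\ord_q(t(1-t))>0$, then $J_t$ has purely toric reduction at $q$, and $J_t[p]$ is finite at $q$ for every odd prime $p\mid e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal{D}_t$ be the curve $u^r=w(w-1)/(w-t)$, of genus $r-1$. The formulas
\[
X=u+u^{-1},\qquad Y=(2w-1-u^r)(u+1)\,u^{-(r+1)/2}
\]
define a map $\mathcal{D}_t\to\mathcal{C}_t$ of degree $2$. So $J_t$ is an isogeny factor of $\Jac(\mathcal{D}_t)$, and $J_t[p]$ is a direct summand of $\Jac(\mathcal{D}_t)[p]$ for odd $p$. It suffices to prove the lemma for $\Jac(\mathcal{D}_t)$.

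In the first case of (a), the four branch points $w=0,1,t,\infty$ stay distinct modulo $q$, and $\mathcal{D}_t$ has good reduction. In the second case write $t=t_0q^{-rj}$ with $t_0$ a $q$-adic unit. Reducing in the coordinates $(w,\,q^{-j}u)$ and $(w/t,\,q^ju)$ gives the curves
\[
u_1^r=-t_0^{-1}w_1(w_1-1)\qquad\text{and}\qquad u_2^r=t_0w_2^2/(w_2-1),
\]
each of genus $(r-1)/2$. They occur as distinct components of multiplicity one in a regular model of $\mathcal{D}_t$. Their genera add up to $r-1$, so the Jacobian has good reduction \cite[Sections 9.2 and 9.5]{BLR}.

For (b), write the equation of $\mathcal{D}_t$ in $\mathbb{P}^1\times\mathbb{P}^1$ as
\[
w(w-1-u^r)=-tu^r\qquad\text{or}\qquad(w-1)(w-u^r)=(1-t)u^r,
\]
according as $\ord_q(t)=e$ or $\ord_q(1-t)=e$. The special fibre consists of two smooth rational curves meeting transversally in $r$ points, and every node has thickness $e$. Hence the reduction is purely toric and the monodromy pairing is divisible by $e$ \cite[Expos\'e IX]{SGA}. Over an unramified extension, the Jacobian is therefore the quotient of a split torus by a lattice whose periods have valuations divisible by $e$. If $p\mid e$, its $p$-torsion is an extension of $(\Z/p\Z)^{r-1}$ by $\mu_p^{r-1}$ given by Kummer classes of units, and so is finite.
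\end{proof}

Now take a solution of \eqref{eqn:ppr} with $p>\max\{5,rC\}$. Note that $Cz$ is odd. Put
\[
t=\frac{x^p}{Cz^r},\qquad\text{so that}\qquad 1-t=\frac{y^p}{Cz^r}.
\]
Since $\ord_2(t(1-t))\geq p$, Proposition~\ref{prop:modular} applies. For a prime $\fp\mid p$ of $K$, let $\rb_\fp$ be the representation on $J_t[\fp]$, with scalars extended to $\overline{\F}_p$. Its determinant is the mod $p$ cyclotomic character $\chi_p$.

By Lemma~\ref{lem:reduction}, $J_t$ has good reduction outside $rCxy$ and is semistable outside $rC$, and $\rb_\fp$ is finite at all primes not dividing $rC$. The conductor exponents of an abelian variety are bounded in terms of its dimension and the local field \cite{BK}. So there is an ideal $\fn$ of $\OO_K$, supported on $rC$ and depending only on $r$ and $C$, which is divisible by the part of the conductor of $\rho_\fp$ above $rC$.

Let $v\mid p$ be a prime of $K$. As $p$ is unramified in $K$ and $\rb_\fp$ is finite at $v$, a theorem of Raynaud \cite[Corollaire 3.4.4]{Raynaud} shows that each character of inertia at $v$ occurring in $\rb_\fp$ has the form
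\begin{equation}\label{eqn:raynaud}
\varphi_j^{\,a_0+a_1p+\dots+a_{j-1}p^{j-1}},\qquad a_i\in\{0,1\},
\end{equation}
where $\varphi_j$ is a fundamental character of some level $j$. The character $\chi_p$ is the one with all $a_i=1$.

\begin{lem}\label{lem:reducible}
If $p$ is large in terms of $r$ and $C$, then $\rb_\fp$ is reducible for every $\fp\mid p$.
\end{lem}

\begin{proof}
Suppose that $\rb_\fp$ is irreducible. We first show that it stays irreducible over $K(\mu_p)$. If not, it is induced from the quadratic subextension of $K(\mu_p)/K$, which is ramified at $v\mid p$. The image of inertia at $v$ is then cyclic, generated by an element whose square is scalar, so the quotient of the two inertial characters has order at most $2$. But by \eqref{eqn:raynaud} this quotient is $\varphi_j^{k}$ with $k=\pm1\pm p\pm\dots\pm p^{j-1}$. As $0<|k|\leq(p^j-1)/(p-1)$, its order is at least $p-1$, a contradiction.

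By Propositions~\ref{prop:modular} and~\ref{prop:lower}, $\rb_\fp$ now arises from one of the finitely many newforms $f$ of level dividing $\fn$. Let $\fq$ be a prime above $2$. Then $\fq\nmid\fn$, while $J_t$ has purely toric reduction at $\fq$. Comparing traces of Frobenius, we see that $p$ divides the norm of
\[
a_\fq(f)^2-(\Norm\fq+1)^2 .
\]
This number is nonzero by the Ramanujan bound \cite{Blasius}, and so $p$ is bounded.
\end{proof}

The next step is a familiar argument with units; compare \cite{FS}.

\begin{lem}\label{lem:chars}
If $p$ is large in terms of $r$ and $C$, then for every $\fp\mid p$ the semisimplification of $\rb_\fp$ is $\psi\oplus\psi^{-1}\chi_p$, where $\psi$ is a character of the narrow ray class group of $K$ modulo $\fn$.
\end{lem}

\begin{proof}
Let $\psi$ be a constituent of $\rb_\fp$. Away from $p$ its conductor divides $\fn$. By \eqref{eqn:raynaud} and class field theory, suitably normalized, the restriction of $\psi$ to $(\OO_K\otimes\Z_p)^*$ is
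\[
u\longmapsto\prod_{\tau\in\Gal(K/\Q)}\tau(u)^{a_\tau}\bmod\fp,\qquad a_\tau\in\{0,1\}.
\]
Hence $\prod_\tau\tau(u)^{a_\tau}\equiv1\pmod\fp$ for every totally positive unit $u\equiv1\pmod\fn$ of $\OO_K$. For each non-constant vector $(a_\tau)$, Dirichlet's unit theorem lets us fix such a unit with $\prod_\tau\tau(u)^{a_\tau}\neq1$. Non-constant vectors therefore occur only for bounded $p$. If the vector is constant, then one of $\psi$ and $\psi^{-1}\chi_p$ is unramified above $p$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Let $K'$ be a Galois extension of $\Q$, depending only on $r$ and $C$, which contains $\mu_r$ and the narrow ray class field of $K$ modulo $\fn$. Let $q\leq Q$ be a prime that splits completely in $K'$, so that $q\equiv1\pmod r$. Suppose that $q\nmid rCpxy$, and let $\fq$ be a prime of $K$ above $q$. Then $J_t$ has good reduction at $\fq$, and Lemma~\ref{lem:chars} gives $a_\fq\equiv q+1$ modulo every $\fp\mid p$, hence modulo $p\OO_K$. Taking the trace to $\Q$, we find that $g(q+1)$ is congruent modulo $p$ to an integer of absolute value at most $2g\sqrt Q$.

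So $q$ lies in one of at most $4g\sqrt Q+1$ residue classes modulo $p$. These classes contain $O(Q^{3/2}/p)=O(Qp^{-\eps/8})$ integers up to $Q$, and the sum of $\log q$ over such primes is $o(Q)$. On the other hand, the sum of $\log q$ over all $q\leq Q$ that split completely in $K'$ is asymptotic to $Q/[K':\Q]$. The proposition follows with $c_0=1/(2[K':\Q])$.
\end{proof}

\subsection{Descent over the cyclotomic field}\label{sec:descent}

For the rest of this section $(x,y)$ is an admissible pair and $p$ is large in terms of $r$. Implied constants depend only on $r$ unless we say otherwise.

Let $L=\Q(\zeta)$ and $\Gamma=\Gal(L/\Q)$, and let $\sigma_a\in\Gamma$ send $\zeta$ to $\zeta^a$. Write $\Z[\Gamma]^-$ for the group of $\theta=\sum e_a\sigma_a$ with $e_{-a}=-e_a$, and define
\[
\Theta=\{\theta\in\Z[\Gamma]^-:\gamma^\theta\text{ is an $r$-th power in }L\}\,/\,r\Z[\Gamma]^- .
\]
This is a $\Gamma$-submodule of $\F_r[\Gamma]$. Every root of unity in $L$ is an $r$-th power, and $r$-th roots in $L$ are unique.

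\begin{lem}\label{lem:stick}
We have $\dim_{\F_r}\Theta\geq\sqrt p-2$.
\end{lem}

\begin{proof}
Let $2\leq k\leq\sqrt p$. By Stickelberger's theorem \cite[Section 6.2]{Washington}, the element $\vartheta_k=\sum_{a=1}^{p-1}\lfloor ka/p\rfloor\sigma_a^{-1}$ annihilates the class group of $L$. By \eqref{eqn:ideal}, $\gamma^{\vartheta_k}$ is the product of a unit, a power of $1-\zeta$ and an $r$-th power. Applying $1-\sigma_{-1}$ turns the first two factors into roots of unity. Hence
\[
\theta_k=(1-\sigma_{-1})\vartheta_k=\sum_{a=1}^{p-1}\bigl(2\lfloor ka/p\rfloor-k+1\bigr)\sigma_a^{-1}
\]
defines an element of $\Theta$. Take $a=\lfloor p/k\rfloor$. The coefficients of $\sigma_a^{-1}$ and $\sigma_{a+1}^{-1}$ in $\theta_k$ differ by $2$. In $\theta_j$ with $j<k$ they are equal, because $j(a+1)<p$. So the $\theta_k$ are linearly independent modulo $r$.
\end{proof}

\begin{rem}
The proof bounds the rank of the Stickelberger ideal modulo $r$. A bound of nearly the same size for the number of nonzero Dirichlet $L$-values modulo $r$ is due to Burungale and Sun \cite{BuSu}.
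\end{rem}

Put $\tau=(\zeta-\zeta^{-1})/(\zeta+\zeta^{-1})$, and let $(s,c)$ be one of the four pairs
\begin{equation}\label{eqn:pairs}
\Bigl(\frac yx,\,-\zeta^{-2}\Bigr),\quad\Bigl(\frac xy,\,-\zeta^{2}\Bigr),\quad\Bigl(\frac{x-y}{x+y},\,-\tau\Bigr),\quad\Bigl(\frac{x+y}{x-y},\,-\tau^{-1}\Bigr).
\end{equation}
In these four cases $\gamma/(1-cs)$ is a rational multiple of $\zeta$, $\zeta^{-1}$, $\zeta+\zeta^{-1}$, $\zeta-\zeta^{-1}$ respectively. So $\gamma^\theta$ and $(1-cs)^\theta$ differ by a root of unity for every $\theta\in\Z[\Gamma]^-$. If $\theta=\sum e_a\sigma_a$ represents an element of $\Theta$, there is thus a unique $\alpha(\theta)\in L^*$ with
\[
\alpha(\theta)^r=\prod_a(1-c_as)^{e_a},\qquad c_a=\sigma_a(c).
\]

We apply Section~\ref{sec:runge} with $M=L(\mu_r)$ and the $D=p-1$ distinct numbers $c_a$. These are units away from $p$, and $|c_a|_v\leq p$ at all places. Hence $\Lambda\ll\log p$, and $R_v=1$ at finite places not dividing $pr$. Let $F^\theta$ be the binomial series with exponents $e_a/r$. For each place $v$ with $\lambda_v>0$ put
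\[
\xi_v(\theta)=\alpha(\theta)/F^\theta_v(s)\in\mu_r .
\]
This is multiplicative in $\theta$ and trivial on $r\Z[\Gamma]^-$. Having fixed an embedding of $M$ in $\mathbb{C}$, we may regard $\xi_v$ as a complex character of $\Theta$. Write $h=h(s)$ and
\[
B=\sum_v\lambda_v\xi_v,\qquad E=\sqrt{p\log p\,(h+\log p)} .
\]
The $r$-th roots of unity add up to zero, so \eqref{eqn:mass} and Proposition~\ref{prop:runge} give
\begin{equation}\label{eqn:B}
B(0)\leq h,\qquad B(\theta)\ll E\quad\text{for all }\theta\in\Theta\setminus\{0\}.
\end{equation}

\subsection{The distribution of the height}

We draw two consequences from \eqref{eqn:B}. The first is a lower bound for the height.

\begin{lem}\label{lem:height}
If \eqref{eqn:small} holds and $p$ is large in terms of $r$, $c_0$, $\eps$, then $\log H\geq p^{3-2\eps/3}$.
\end{lem}

\begin{proof}
By symmetry we may assume that the primes dividing $y$ contribute at least $c_0Q/2$ to \eqref{eqn:small}. Take $s=y/x$, so that $h=\log H$.

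Call a prime $q\neq p$ \emph{generic} if $\sigma_q$ generates a subgroup of $\Gamma$ of index at most $p^{1/5}$. The number of elements of $\Gamma$ of order less than $p^{4/5}$ is at most $p^{4/5}$ times the number of divisors of $p-1$, which is $O(p^{9/10})$. So the primes that are not generic contribute $O(Qp^{-1/10}\log p)$ to \eqref{eqn:small}, and the generic primes dividing $y$ contribute at least $c_0Q/3$.

For each divisor $j\leq p^{1/5}$ of $p-1$ choose a generator $\sigma^{(j)}$ of the subgroup of $\Gamma$ of index $j$, and let
\[
\Theta_0=\bigcap_j\,(\sigma^{(j)}-1)\Theta .
\]
The codimension of $(\sigma^{(j)}-1)\Theta$ in $\Theta$ is the dimension of the subspace fixed by $\sigma^{(j)}$. This is at most $j$, since $\Theta\subseteq\F_r[\Gamma]$. By Lemma~\ref{lem:stick},
\[
\dim\Theta_0\geq\sqrt p-2-p^{2/5}\geq\sqrt p/2 .
\]

Let $q\equiv1\pmod r$ be a generic prime dividing $y$, and let $v$ be a place of $M$ above $q$. The Frobenius automorphism of $M$ at $q$ extends continuously to $M_v$. It acts on $L$ as $\sigma_q$, and it fixes $s$ and $\mu_r$. Applying it to the definition of $\xi_v$ gives $\xi_v(\sigma_q\theta)=\xi_v(\theta)$. Hence $\xi_v$ is invariant under one of the $\sigma^{(j)}$, and so is trivial on $\Theta_0$. Also $\sum_{v\mid q}\lambda_v=\ord_q(y)\log q\geq\log q$.

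Now average $B$ over $\Theta_0$. Every character has average $0$ or $1$, so \eqref{eqn:B} yields
\[
c_0Q/3\leq h/\#\Theta_0+O(E).
\]
It follows that $h\gg Q^2/(p\log p)=p^{3-\eps/2}/\log p$, with a constant depending on $r$ and $c_0$.
\end{proof}

The second consequence is that a few places cannot carry much of the height. The moment argument below is the usual one for showing that a set of small bias must be large; compare \cite{AGHP}.

\begin{lem}\label{lem:spread}
Let $s$ be as in \eqref{eqn:pairs}, and let $\Sigma$ be a set of $k$ places of $\Q$, where $1\leq k\leq p^{3/2}$. Then
\[
\sum_{q\in\Sigma}\log^+|1/s|_q\ll e^{-\sqrt p/2}\,h+\log p\,\sqrt{k\,p^{3/2}(h+\log p)} .
\]
\end{lem}

\begin{proof}
Let $V$ be the set of places of $M$ above $\Sigma$ with $\lambda_v>0$, and let $\lambda=\sum_{v\in V}\lambda_v$. By \eqref{eqn:mass} the left-hand side is at most $\lambda+\Lambda$, so it suffices to bound $\lambda$, which we may assume is positive. We have $\#V\leq W:=kpr$. Write $\langle\,\cdot\,\rangle$ for the average over $\Theta$, and put
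\[
b=\frac1\lambda\sum_{v\in V}\lambda_v\xi_v,\qquad \ell=\Bigl\lfloor\frac{\sqrt p}{10\log p}\Bigr\rfloor,\qquad\delta=\bigl\langle|b|^{2\ell}\bigr\rangle^{1/2\ell}.
\]
The function $b^\ell$ is a convex combination of at most $\binom{W+\ell-1}{\ell}\leq(6W/\ell)^\ell$ characters. By Parseval's identity and the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:delta}
\delta^{2\ell}\geq\Bigl(\frac{\ell}{6W}\Bigr)^\ell\geq p^{-3\ell}\geq e^{-3\sqrt p/10}.
\end{equation}

Both $B-\lambda b$ and $b^{\ell-1}\overline{b}^{\,\ell}$ are combinations of characters with non-negative coefficients, so their product has non-negative average. Using \eqref{eqn:B} and H\"older's inequality, we get
\[
\lambda\delta^{2\ell}\leq\bigl\langle B\,b^{\ell-1}\overline{b}^{\,\ell}\bigr\rangle\leq\frac{h}{\#\Theta}+O\bigl(E\,\delta^{2\ell-1}\bigr).
\]
Lemma~\ref{lem:stick} gives $\#\Theta\geq3^{\sqrt p-2}$, so by \eqref{eqn:delta} we have $\lambda\ll e^{-\sqrt p/2}h+E/\delta$. The first inequality in \eqref{eqn:delta} gives $\delta^{-2}\leq6W/\ell\ll k\sqrt p\log p$, and the lemma follows.
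\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cyclo}]
The first inequality in \eqref{eqn:concl} follows from Lemma~\ref{lem:height}. Given $w$, let $s$ be the fraction in \eqref{eqn:pairs} with numerator $w$. As $xy$ is even, this fraction is in lowest terms, and $h\geq\log H\geq p^{3-2\eps/3}$. Lemma~\ref{lem:spread} becomes
\begin{equation}\label{eqn:final}
\sum_{q\in\Sigma}\log^+|1/s|_q\ll\sqrt k\,p^{-3/4+\eps/3}(\log p)\,h .
\end{equation}
If $\Sigma$ consists of $\infty$ and the primes dividing $w$, the left-hand side equals $h$. For large $p$ this is incompatible with $\omega(w)\leq p^{3/2-\eps}$. If $\Sigma=\{\infty\}$, the left-hand side equals $h-\log|w|$. Hence
\[
\log|w|>(1-p^{-3/4+\eps})h\geq(1-p^{-3/4+\eps})\log H .\qedhere
\]
\end{proof}

\begin{rem}
Lemma~\ref{lem:spread} does not use the modular approach. If the numerator of $s$ is $\pm1$, it gives $h\ll p^{3/2}(\log p)^2$. Taking $y=-1$, we see that integer solutions with $|x|\geq2$ of the Nagell--Ljunggren equation $(x^p-1)/(x-1)=z^r$ satisfy $\log|x|\ll p^{3/2}(\log p)^2$ for $p$ large in terms of $r$. We have no counterpart of Proposition~\ref{prop:small} for that equation.
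\end{rem}

\section{Proofs of Theorems~\ref{thm:consec} and~\ref{thm:abel}}\label{sec:general}

It remains to pass from prime exponents to arbitrary ones. We use two known results. Darmon and Granville \cite[Theorem 2]{DG} showed that $X^d\pm Y^d=CZ^m$ has finitely many solutions with $\gcd(X,Y,Z)=1$ whenever $2/d+1/m<1$. Darmon and Merel \cite{DM} showed that $X^p+Y^p=Z^2$ has no solutions in nonzero coprime integers for primes $p\geq7$.

\begin{proof}[Proof of Theorem~\ref{thm:abel}]
Suppose first that $ab$ is even. Let $p_1>\max\{9,C\}$ be large in terms of $m$, $C$, $\eps$. If $n$ has a divisor $d$ with $5\leq d\leq p_1$, then $a^{n/d}$ belongs to a finite set, by the theorem of Darmon and Granville. Since $a\geq2$, this bounds $n$.

We may therefore assume that $n>4$ has no such divisor. Then $n=un_1$, where $u\leq4$, $n_1>1$, and every prime factor of $n_1$ exceeds $p_1$. Let $p$ be the largest prime factor of $n_1$, and put $x=a^u$ and $y=\pm b^u$. As $n_1$ is odd,
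\[
\bigl(x^{n_1/p}\bigr)^p+\bigl(y^{n_1/p}\bigr)^p=Cz^m .
\]
If $m$ is a power of $2$, this contradicts the theorem of Darmon and Merel. Otherwise let $r$ be an odd prime dividing $m$. We apply the results of Section~3 with $1/4$ in place of $\eps$. Proposition~\ref{prop:small} gives \eqref{eqn:small} for the pair $(x^{n_1/p},y^{n_1/p})$, and hence for $(x,y)$.

Next we check that $(x,y)$ is admissible. A prime $q\neq p$ dividing $\Phi$ exceeds $p$, so it divides neither $C$ nor $n_1$. By Lemma~\ref{lem:factor},
\[
\ord_q(\Phi)=\ord_q(x^{n_1}+y^{n_1})=m\ord_q(z),
\]
which is divisible by $r$.

Proposition~\ref{prop:cyclo} now shows that $\log a>p^2$, and that
\[
\omega(w)>p,\qquad |w|>a^{u(1-1/\sqrt p)}\qquad\text{for }w\in\{x,\,y,\,x+y,\,x-y\}.
\]
So $\omega(a)>p$, $\omega(b)>p$ and $b>a^{1-1/\sqrt p}$. Since $x+y$ divides $Cz^m$, we have $\omega(z)>p-\omega(C)$. One of $x\pm y$ equals $a^u-b^u\leq4(a-b)a^{u-1}$, so $a-b>\frac14a^{1-4/\sqrt p}$. For $p_1$ large enough these bounds give the stated inequalities, and show that $z$ is not a prime power.

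Suppose finally that $ab$ and $C$ are odd. Then $z$ is even. For $n>\max\{6,C\}$, Zsigmondy's theorem provides a prime $q\equiv1\pmod n$ dividing $a^n\pm b^n$. This prime is odd and divides $z$, so again $z$ is not a prime power.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:consec}]
The integers $a=x+1$ and $b=x$ are coprime and $ab$ is even. For large $n$, Theorem~\ref{thm:abel} with $C=1$ and $\eps=1/2$ would give $1=a-b>\sqrt a$, which is false. For each of the finitely many remaining $n\geq4$, the polynomial $(X+1)^n\pm X^n$ has at least three roots, all simple. So \eqref{eqn:consec} has finitely many solutions by Siegel's theorem.
\end{proof}

\begin{rem}
If $m$ is not a power of $2$, the same argument bounds $n$ in $(x+k)^n\pm x^n=Cz^m$, with $x\geq1$, for any fixed $C\geq1$ and odd $k\geq1$. Indeed, dividing by $\gcd(x,k)^n$ gives an equation as in Theorem~\ref{thm:abel} with $a-b\leq k$ and $ab$ even, whose coefficient lies in a finite set modulo $m$-th powers. For small $\eps$ the theorem makes $a$ both less than $k^2$ and divisible by more than $1/\eps$ primes.
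\end{rem}

\section{The remaining cases}

We have not solved \eqref{eqn:nnm} for large $n$. When $z$ is odd, our results leave room for very large solutions in which $a$, $b$ and $a\pm b$ all have many prime factors and similar logarithmic size. When $z$ is even, $J_t$ has good reduction at $2$ and the proof of Lemma~\ref{lem:reducible} breaks down. In that case we do not know how to exclude that $a$ or $b$ is a prime power.

The bound for $n$ in Theorems~\ref{thm:consec} and~\ref{thm:abel} depends on $m$, through the newforms in Lemma~\ref{lem:reducible} and the field $K'$. It is effective for prime $n$. For general $n$ the bound we obtain is not, because the theorem of Darmon and Granville rests on Faltings' theorem.

\end{document}
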